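\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E\,}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\Lip}{\mathrm{Lip}_c}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.} }
\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Large deviations for additive functionals of the fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
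\maketitle

\begin{abstract}
\noindent The Donsker--Varadhan large deviation principle is established for the occupation measure of the $d$-dimensional fractional Brownian motion, for every Hurst index and every dimension. It yields the large deviations of additive functionals, the logarithmic tails of self-intersection local times, the asymptotics of the fractional Wiener sausage and a functional law of the iterated logarithm. The proof uses a finite range decomposition, at a scale which is chosen according to the path.
\end{abstract}

\section{Introduction}

Consider a fractional Brownian motion (fBm) $\{B(t),t\ge0\}$ in $\R^d$ with Hurst index $H\in(0,1)$, and its normalized occupation measure
\[
\mu_T=\frac1T\int_0^T\delta_{B(s)}\,ds .
\]
When $Hd<1$, the measure $T\mu_T$ has a jointly continuous density $L_T(x)$, the local time (see \cite{GH}). In this range the typical behavior of an additive functional $\int_0^Tf(B(s))\,ds$ is well understood. After division by $T^{1-Hd}$ it converges in law to $L_1(0)\int f$. If $\int f=0$ and $\frac1{d+2}<H<\frac1d$, it obeys a central limit theorem of order $T^{(1-Hd)/2}$, due to Hu, Nualart and Xu \cite{HNX} and to Nualart and Xu \cite{NX}. This is the fractional version of the theorem of Papanicolaou, Stroock and Varadhan \cite{PSV}; see \cite{JNNP} for later developments.

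For Markov processes these two limit theorems are completed by a third one, the large deviation principle of Donsker and Varadhan \cite{DV1}. It describes the values of order $T$, and it also governs nonlinear functionals of the occupation measure. We prove this principle for the fBm.

Let $\cM$ be the set of measures on $\R^d$ of total mass at most one. With the vague topology it is compact and metrizable. We write $\mu(V)=\int V\,d\mu$, we identify a measure with its density when it has one, and we denote by $\Lip$ the space of compactly supported Lipschitz functions on $\R^d$.

\begin{theorem}\label{th1}
Let $H\in(0,1)$ and $d\ge1$. For every $V\in\Lip$ the limit
\begin{equation}\label{Lambda}
\Lambda(V)=\lim_{T\to\infty}\frac1T\log\E\exp\Big(\int_0^TV(B(s))\,ds\Big)
\end{equation}
exists. Set $I(\mu)=\sup_{V\in\Lip}\{\mu(V)-\Lambda(V)\}$. Then, for every Borel set $\Gamma\subset\cM$,
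\[
-\inf_{\Gamma^\circ}I\le\liminf_{T\to\infty}\frac1T\log P(\mu_T\in\Gamma)
\le\limsup_{T\to\infty}\frac1T\log P(\mu_T\in\Gamma)\le-\inf_{\overline\Gamma}I .
\]
The rate function is convex and lower semicontinuous, and has the following properties.
\begin{itemize}
\item[(i)] It is invariant under the isometries of $\R^d$. The dilation $x\mapsto rx$ multiplies it by $r^{-1/H}$, and $I(m\mu)=mI(\mu)$ for $0<m\le1$.
\item[(ii)] It vanishes only at $\mu=0$ and is finite on a dense set. If $I(\mu)<\infty$, then $\mu$ has a density, which is bounded and continuous when $Hd<1$.
\end{itemize}
\end{theorem}

On probability measures the vague and weak topologies agree, so Theorem \ref{th1} contains the weak large deviation principle in its classical form. For $H=\frac12$ one has $I(\rho)=\frac12\int|\nabla\sqrt\rho|^2$. The speed is $T$ for every $H$, in spite of the memory of the increments.

The first consequence concerns the functionals studied in \cite{HNX,NX}.

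\begin{theorem}\label{th2}
Suppose that $f$ is bounded, measurable and tends to zero at infinity, or that $Hd<1$ and $f\in L^1(\R^d)$. Then $\frac1T\int_0^Tf(B(s))\,ds$ satisfies the large deviation principle with speed $T$ and good rate function
\[
J_f(u)=\inf\{I(\mu):\ I(\mu)<\infty,\ \mu(f)=u\}.
\]
If $Hd<1$, the same is true of $\frac1T\int L_T\,df$ for every finite signed measure $f$, where $\mu(f)$ now means the integral of the continuous density of $\mu$ against $f$.
\end{theorem}

For an integer $p\ge2$, the quantity $\|L_1\|_p^p=\int L_1(x)^p\,dx$ is the $p$-fold self-intersection local time of $B$.

\begin{theorem}\label{th3}
Suppose that $Hd<1$ and $1<p\le\infty$. Set $\beta=Hd(1-\frac1p)$ and
\[
\kappa_p=\inf\{I(\rho):\ \rho\text{ is a probability density},\ \|\rho\|_p=1\}.
\]
Then $0<\kappa_p<\infty$ and
\[
\lim_{a\to\infty}a^{-1/\beta}\log P(\|L_1\|_p\ge a)=-\kappa_p .
\]
\end{theorem}

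Let $D_b$ be the closed ball of radius $b$ centered at the origin, and let $\omega_d=\vol(D_1)$. Fix $a>0$ and consider the sausage $S_T=\bigcup_{t\le T}(B(t)+D_a)$. Then $\E e^{-\nu\,\vol(S_T)}$ is the probability that the fBm survives until time $T$ among Poissonian traps of radius $a$ and intensity $\nu$.

\begin{theorem}\label{th4}
Let $H\in(0,1)$, $d\ge1$ and $\lambda=\min\{I(\mu):\mu(D_1)=1\}$. Then $0<\lambda<\infty$,
\begin{equation}\label{ball}
\lim_{T\to\infty}\frac1T\log P\Big(\sup_{t\le T}|B(t)|\le b\Big)=-\lambda b^{-1/H}\qquad(b>0),
\end{equation}
and, for all $a,\nu>0$,
\[
\lim_{T\to\infty}T^{-\frac{Hd}{1+Hd}}\log\E e^{-\nu\,\vol(S_T)}
=-(1+Hd)\,(\nu\omega_d)^{\frac1{1+Hd}}\Big(\frac{\lambda}{Hd}\Big)^{\frac{Hd}{1+Hd}} .
\]
\end{theorem}

Finally, let $\widehat\mu_t$ be the image of $\mu_t$ under the map $x\mapsto(t^{-1}\log\log t)^Hx$.

\begin{theorem}\label{th5}
Let $H\in(0,1)$ and $d\ge1$. Almost surely, the set of limit points of $\widehat\mu_t$ in $\cM$, as $t\to\infty$, is $\{I\le1\}$. In the setting of Theorem \ref{th3}, almost surely,
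\[
\limsup_{t\to\infty}\frac{\|L_t\|_p}{t^{1-\beta}(\log\log t)^{\beta}}=\kappa_p^{-\beta}.
\]
\end{theorem}

For the Brownian motion these results are due to Donsker and Varadhan \cite{DV1,DV2,DV3} and, for the $L^p$ norms, to Chen and Li \cite{CL}. For $H\ne\frac12$ the closest work is that of Chen, Li, Rosi\'nski and Shao \cite{CLRS}. They found the logarithmic tails of $L_1(0)$ and of the mutual intersection local time of independent fBms; their constant for $L_1(0)$ is our $\kappa_\infty$. Song \cite{So} treated some other homogeneous functionals, and Li and Linde \cite{LL} proved the existence of the limit (\ref{ball}) for $d=1$. These papers apply subadditivity to one particular functional at a time. The principles available for empirical measures of Gaussian processes \cite{DV4,CK,BD} concern stationary processes with a bounded spectral density or strong mixing properties. To the best of our knowledge, for $H\neq\frac12$ neither Theorem \ref{th1}, nor Theorem \ref{th3} with $p<\infty$, nor the sausage asymptotics were known. We do not obtain a closed formula for $I$. Even the small ball constant $\lambda$ is not known explicitly when $H\ne\frac12$.

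The proof starts from a decomposition $B=U_R+Y_R$, where $U_R$ is stationary with range of dependence $R$ and $Y_R$ is smooth. Decompositions of this kind are standard in renormalization \cite{BGM}. For the lower bound we force $Y_R$ to be small, a device which goes back to \cite{LL,CLRS}. The difficulty lies in the upper bound. At a cost $e^{-cT}$ the process $Y_R$ can make excursions of height $R^{H+1/2}$, and these interact with $U_R$ at the leading order, however large $R$ is. The new point is that this cannot happen at many scales at once. Among a large finite set of scales there is, with overwhelming probability, one at which $Y_R$ is locally almost affine, and the path decouples at that scale. The resulting estimate is uniform over potentials with a bounded number of wells in arbitrary positions. This uniformity plays the role of the compactification of Mukherjee and Varadhan \cite{MV}.

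Section 2 contains the Gaussian preliminaries and Section 3 the main estimates. Theorem \ref{th1} is proved in Section 4 and its consequences in Sections 5--7. The positive constants $c$ and $C$ need not be the same at each occurrence. In Sections 2 and 3 they depend only on $H$ and $d$ unless otherwise stated, and $C_M$ depends also on $M$. Later they may depend on the parameters fixed in a proof, but never on the time horizon.

\section{Preliminaries}

The coordinates of $B$ are independent, with $\E|B^i(t)-B^i(s)|^2=|t-s|^{2H}$. Put $\cF_s=\sigma(B(u),u\le s)$. We use four standard facts.

First, given $\cF_s$, the vector $B(t)$, $t>s$, is Gaussian with covariance at least $c_0(t-s)^{2H}\mathrm{Id}$, where $c_0>0$ (Pitt \cite{Pi}). Second, by scaling and Fernique's theorem,
\begin{equation}\label{Omega}
P(\Omega_T^c)\le Ce^{-cT^2}\quad(T\ge1),\qquad\text{where }\ \Omega_T=\Big\{\sup_{t\le T}|B(t)|\le T^2\Big\}.
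\end{equation}
Third, if $Z$ is a centered Gaussian vector in a Hilbert space, with covariance operator $Q$, then
\begin{equation}\label{quad}
\log\E e^{\theta\|Z\|^2}\le2\theta\,\mathrm{tr}\,Q\qquad\text{for }0\le4\theta\|Q\|\le1 .
\end{equation}
Fourth, the Gaussian correlation inequality \cite{Ro} says that closed, convex, symmetric sets are positively correlated under a centered Gaussian law. It passes to continuous processes by approximation.

The next bound is well known (see the survey \cite{LS}). We recall the argument.

\begin{lemma}\label{small}
Let $\{Z(t),t\ge0\}$ be a continuous centered Gaussian process in $\R^d$ such that $\|Z(t)-Z(s)\|_{L^2(\Omega)}\le K|t-s|^\gamma$, where $0<\gamma\le1$. Then, with $C=C(d,\gamma)$,
\[
P\Big(\sup_{t\le T}|Z(t)-Z(0)|\le\delta\Big)\ge\exp\big(-C-CT(K/\delta)^{1/\gamma}\big).
\]
\end{lemma}

\begin{proof}
After rescaling time and space and increasing $T$, we may take $K=1$, $\delta=\sqrt d\sum_{n\in\mathbb Z}2^{-\gamma|n|/2}$ and $T=2^m$ with $m\ge0$. The event occurs if, for every $n\le m$, each coordinate of the increment of $Z$ over each dyadic subinterval of length $2^n$ is at most $2^{-\gamma|n|/2}$ in absolute value. There are $d2^{m-n}$ such conditions at level $n$. Each has probability at least $e^{-C(1+n)}$ if $n\ge0$, and at least $\exp(-Ce^{-2^{\gamma|n|}/2})$ if $n<0$. By the correlation inequality, they all hold with probability at least $\exp(-C2^m)$.
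\end{proof}

Fix a smooth real function $\varphi$ supported in $[-\frac12,\frac12]$ with $\int\varphi\ne0$. Let $W$ be an $\R^d$-valued white noise on $\R\times(0,\infty)$, and set
\begin{equation}\label{rep}
B(t)=\int_0^\infty\!\!\int_\R r^{H-1}\Big[\varphi\Big(\frac{t-u}r\Big)-\varphi\Big(\frac{-u}r\Big)\Big]W(du,dr).
\end{equation}
The variance of $B^i(t)-B^i(s)$ is
\begin{equation}\label{var}
\int_0^\infty r^{2H-1}\big\|\varphi(\cdot+|t-s|/r)-\varphi\big\|_2^2\,dr,
\end{equation}
a finite multiple of $|t-s|^{2H}$. We normalize $\varphi$ so that $B$ is the fBm. For $R\ge1$ define
\[
U_R(t)=\int_0^R\!\!\int_\R r^{H-1}\varphi\Big(\frac{t-u}r\Big)W(du,dr),\qquad Y_R(t)=B(t)-U_R(t),\qquad\delta_R=R^{\frac{H-1}2}.
\]
Thus $Y_R$ is the sum of $-U_R(0)$ and of the part $r>R$ of (\ref{rep}). It has smooth paths. Spectral densities below refer to one coordinate, and are normalized so that the covariance of a process with density $\sigma$ is $\frac1{2\pi}\int e^{it\xi}\sigma(\xi)\,d\xi$.

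\begin{lemma}\label{dec}
\begin{itemize}
\item[(a)] The process $U_R$ is stationary, and $U_R(t)\overset{d}{=}R^HU_1(t/R)$ as processes. Its spectral density is $R^{2H+1}\sigma(R\xi)$, where $c(1+\xi^2)^{-2}\le\sigma(\xi)\le C$.
\item[(b)] The restrictions of $U_R$ to intervals at mutual distances at least $R$ are independent. The process $Y_R$ is independent of $\{U_R(t),t\ge R\}$. If $R'>R$, then $U_{R'}-U_R$ is independent of $U_R$.
\item[(c)] If $Z=Y_R$, or $Z=U_{R'}-U_R$ with $R'>R$, then
\[
\liminf_{T\to\infty}\frac1T\log P\Big(\sup_{t\le T}|Z(t)|\le\delta_R\Big)\ge-C\delta_R .
\]
\item[(d)] The processes $R^{\frac32-H}Y_R''$, $R\ge1$, are jointly stationary. Their spectral densities are $\psi(R\xi)$, where $\psi(\xi)\le C\min(|\xi|,\xi^{-2})$.
\end{itemize}
\end{lemma}

\begin{proof}
The scale $r$ contributes $r^{2H}|\widehat\varphi(r\xi)|^2dr$ to the spectral density. Hence
\[
\sigma(\xi)=\int_0^1r^{2H}|\widehat\varphi(r\xi)|^2dr,\qquad
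\psi(\xi)=|\xi|^{3-2H}\int_{|\xi|}^\infty r^{2H}|\widehat\varphi(r)|^2dr .
\]
Since $\widehat\varphi(0)\ne0$, we have $\sigma(\xi)\ge c\min(1,|\xi|^{-1-2H})$. Since $\widehat\varphi$ decays rapidly, (a) and (d) follow. Part (b) holds because $U_R(t)$ depends only on the noise in $(t-\frac R2,t+\frac R2)\times(0,R]$. For (c), the part $r>R$ of (\ref{var}) shows that $\|Z(t)-Z(s)\|_{L^2(\Omega)}\le C\delta_R^2|t-s|$. Apply Lemma \ref{small} with $\delta=\delta_R/2$, and intersect with $\{|Z(0)|\le\delta_R/2\}$ using the correlation inequality.
\end{proof}

\begin{lemma}\label{shift}
Let $\ell\ge R\ge1$, let $V$ be measurable with $|V|\le M$, and put
\[
\Phi(y)=\log\E\exp\Big(\int_0^\ell V(U_R(t)+y(t))\,dt\Big)
\]
for continuous $y:[0,\ell]\to\R^d$. If $z$ is of class $C^2$, then
\[
|\Phi(y+z)-\Phi(y)|\le C\sqrt{M\ell}\;R^{-H-\frac12}\Big(\int_0^\ell\big(|z|^2+R^4|z''|^2\big)dt\Big)^{1/2}.
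\]
\end{lemma}

\begin{proof}
By Lemma \ref{dec}(a), the Sobolev space $H^2(\R)$ embeds in the Cameron--Martin space of $U_1$. A function on an interval of length at least one extends to $\R$ with $H^2$ norm at most $C(\|z\|_2+\|z''\|_2)$. By scaling, $z$ therefore extends to a Cameron--Martin path of $U_R$ whose norm $N$ is at most $CR^{-H-1/2}(\int_0^\ell|z|^2+R^4|z''|^2)^{1/2}$. The Cameron--Martin formula and H\"older's inequality with exponent $1+\eta$ give
\[
\Phi(y+z)\le\frac{\Phi(y)+\eta M\ell}{1+\eta}+\frac{N^2}{2\eta}\le\Phi(y)+2\eta M\ell+\frac{N^2}{2\eta},
\]
because $|\Phi|\le M\ell$. Optimize over $\eta>0$, and exchange the roles of $y$ and $y+z$.
\end{proof}

\section{Technical estimates}

For $M\ge1$, let $\cL_M$ be the set of functions on $\R^d$ whose supremum norm and Lipschitz constant are at most $M$. Let $\cK_M$ consist of those $V\in\cL_M$ for which $\{V>0\}$ can be covered by at most $M$ balls of radius one. The centers of these balls are arbitrary. We write $V^x=V(x+\cdot)$ and
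\[
\mathcal Z_T(V)=\E\exp\Big(\int_0^TV(B(t))\,dt\Big),\qquad
\Lambda_{R,\ell}(V)=\frac1\ell\log\E\exp\Big(\int_0^\ell V(U_R(t))\,dt\Big).
\]
By the \emph{windows of length $\ell$} we mean the intervals $[j(\ell+R)-\ell,\,j(\ell+R)]$, $j\ge1$. The restrictions of $U_R$ to the windows are independent, identically distributed up to a time shift, and independent of $Y_R$. The windows contained in $[0,T]$ cover this interval except for a set of measure at most $\frac{TR}{\ell+R}+\ell+R$. It follows that, for $V\in\cL_M$, the limit $\Lambda_R(V)=\lim_{\ell\to\infty}\Lambda_{R,\ell}(V)$ exists and
\begin{equation}\label{window}
|\Lambda_R(V)-\Lambda_{R,\ell}(V)|\le2MR/\ell .
\end{equation}
Set $\overline\Lambda_R(V)=\sup_x\Lambda_R(V^x)$.

\begin{proposition}\label{limR}
For $V\in\cL_M$ the limit $\Lambda_\infty(V)=\lim_{R\to\infty}\Lambda_R(V)$ exists. It satisfies $\Lambda_\infty(V^x)=\Lambda_\infty(V)$ and
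\begin{equation}\label{compare}
\overline\Lambda_R(V)\le\Lambda_\infty(V)+C_M\delta_R,\qquad
\liminf_{T\to\infty}\frac1T\log\mathcal Z_T(V)\ge\Lambda_\infty(V).
\end{equation}
If $V$ has compact support, then $\Lambda_\infty(V)\ge0$.
\end{proposition}

\begin{proof}
Let $R'>R$. Restricting to the event that $|U_{R'}-U_R|\le\delta_R$ and using Lemma \ref{dec}(b),(c), we get $\Lambda_{R'}(V^x)\ge\Lambda_R(V^x)-C_M\delta_R$. Lemma \ref{shift} with $z\equiv x$ gives
\[
|\Lambda_{R'}(V^x)-\Lambda_{R'}(V)|\le C_M|x|\,(R')^{-H-\frac12}.
\]
Hence $\liminf_{R'\to\infty}\Lambda_{R'}(V)\ge\overline\Lambda_R(V)-C_M\delta_R$. Since $\overline\Lambda_R\ge\Lambda_R$ and $\delta_R\to0$, the limit exists, is translation invariant, and satisfies the first inequality in (\ref{compare}).

In the same way, restricting to $|Y_R|\le\delta_R$ and discarding the time interval $[0,R]$ shows that $\liminf\frac1T\log\mathcal Z_T(V)\ge\Lambda_R(V)-C_M\delta_R$. This gives the second inequality. If $V$ has compact support, then $\Lambda_{R,\ell}(V^x)\to0$ as $|x|\to\infty$. So $\overline\Lambda_R(V)\ge0$ by (\ref{window}), and $\Lambda_\infty(V)\ge0$.
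\end{proof}

The next proposition says that a shift with small curvature does not increase the free energy of a window.

\begin{proposition}\label{affine}
Let $V\in\cK_M$, $R\ge1$, $A\ge1$ and $\ell=AR$. For every $y\in C^2([0,\ell];\R^d)$, the quantity $\Phi(y)$ of Lemma \ref{shift} satisfies
\[
\Phi(y)\le\ell\,\overline\Lambda_R(V)^++C_M\ell\,(A^{-1/4}+R^{-1})
+C_MA^2\Big(\ell R^{3-2H}\int_0^\ell|y''|^2dt\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
\step1 Put $z(t)=y(t)-y(0)-ty'(0)$. Then $\int_0^\ell|z|^2\le\ell^4\int_0^\ell|y''|^2$. By Lemma \ref{shift}, removing $z$ changes $\Phi$ by at most the last term of the statement. So we may assume that $y(t)=x+tv$.

\step2 Suppose that $|v|\le A^{-1/2}R^{H-1/2}$. The windows of length $\ell_0=A^{1/4}R$ cover $[0,\ell]$ except for a set of measure at most $3\ell A^{-1/4}$. On each of them, replace $y$ by its value at the left endpoint. By Lemma \ref{shift} this changes the logarithm of the expectation over that window by at most
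\[
C_M\,\ell_0^{1/2}R^{-H-\frac12}\,|v|\,\ell_0^{3/2}\le C_M\ell_0A^{-1/4}.
\]
By (\ref{window}), each window then contributes at most $\ell_0(\overline\Lambda_R(V)+C_MA^{-1/4})$. The windows are independent, so the claim follows.

\step3 Suppose that $|v|>A^{-1/2}R^{H-1/2}$. Let $w=KR^{H+1/2}$, where $K=K(M)\ge1$ is such that $4M\sup\sigma\le K^2$. Consider the centers of the balls which cover $\{V>0\}$. The set of times at which $x+tv$ is within distance $2w$ of one of them has measure at most $4Mw/|v|\le C_M\ell A^{-1/2}$. At every other time,
\[
V(x+tv+U_R(t))\le M\mathbf 1_{\{|U_R(t)|>w\}}\le Mw^{-2}|U_R(t)|^2 .
\]
The covariance operator of $U_R$ on $L^2([0,\ell];\R^d)$ has norm at most $R^{2H+1}\sup\sigma$ and trace $C\ell R^{2H}$. Therefore (\ref{quad}) gives $\Phi(y)\le C_M\ell(A^{-1/2}+R^{-1})$.
\end{proof}

For a fixed $R$, the curvature
\[
\mathcal E_R(T)=R^{3-2H}\int_0^T|Y_R''(t)|^2dt
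\]
is of order $T$ with a probability $e^{-cT}$ that cannot be neglected. However, the total curvature over all dyadic scales is no larger.

\begin{lemma}\label{scales}
For every finite set $\cR\subset\{1,2,4,8,\dots\}$ and every $T>0$,
\[
P\Big(\sum_{R\in\cR}\mathcal E_R(T)>C_MT\Big)\le e^{-MT},
\]
where $C_M$ does not depend on $\cR$.
\end{lemma}

\begin{proof}
The sum is the squared norm of the Gaussian vector $(R^{3/2-H}Y_R'')_{R\in\cR}$ in $L^2([0,T];\R^{d})^{\cR}$. The spatial coordinates are independent. For each of them, the norm of the spectral density matrix at $\xi$ is at most its trace, which is
\[
\sum_{R\in\cR}\psi(R\xi)\le C\sum_{j\in\mathbb Z}\min\big(2^j|\xi|,(2^j\xi)^{-2}\big)\le C .
\]
So the covariance operator has norm at most $C$. Its trace is $\frac{dT}{2\pi}\sum_{R\in\cR}R^{-1}\int\psi\le CT$. By (\ref{quad}), $\E\exp(c\sum_R\mathcal E_R(T))\le e^{CT}$, and Chebyshev's inequality concludes.
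\end{proof}

We come to the main estimate.

\begin{proposition}\label{upper}
Given $M,R_0\ge1$ and $\eps>0$, there are a finite set $\cR\subset[R_0,\infty)$ and $T_0$ such that
\begin{equation}\label{up1}
\frac1T\log\mathcal Z_T(V)\le\eps+\max_{R\in\cR}\overline\Lambda_R(V)^+\qquad(T\ge T_0,\ V\in\cK_M).
\end{equation}
Consequently the limit (\ref{Lambda}) exists and equals $\Lambda_\infty(V)$ for $V\in\Lip$, and
\begin{equation}\label{up2}
\limsup_{T\to\infty}\ \sup_{V\in\cK_M\cap\Lip}\Big(\frac1T\log\mathcal Z_T(V)-\Lambda(V)\Big)\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cR$ consist of $N$ powers of two, all at least $R_1\ge R_0$, and let $A\ge1$. Put $E_R=\{\mathcal E_R(T)\le C_MT/N\}$, with the constant of Lemma \ref{scales}. By that lemma, the probability that none of the events $E_R$, $R\in\cR$, occurs is at most $e^{-MT}$. Hence
\[
\mathcal Z_T(V)\le1+\sum_{R\in\cR}\E\Big[\mathbf 1_{E_R}\exp\int_0^TV(U_R(t)+Y_R(t))\,dt\Big].
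\]
In the term of index $R$, condition on $Y_R$, which determines $E_R$. Apply Proposition \ref{affine} on each window of length $\ell=AR$ contained in $[0,T]$, and bound $V$ by $M$ elsewhere. By the Cauchy--Schwarz inequality, the curvature terms add up to at most $C_MA^2(T\mathcal E_R(T))^{1/2}$. So the logarithm of this term is at most
\[
T\,\overline\Lambda_R(V)^++C_MT\big(A^{-1/4}+R_1^{-1}+A^2N^{-1/2}\big)+M(A+1)R .
\]
Choose $A$ and $R_1$, then $N$, and finally $T_0$. This proves (\ref{up1}). The other assertions follow from Proposition \ref{limR}, since $R_0$ is arbitrary and every $V\in\Lip$ belongs to some $\cK_M$.
\end{proof}

We also need to control small spatial scales. Fix a smooth even probability density $k$ supported in $D_1$, and put $k_r=r^{-d}k(\cdot/r)$. Let $p_t$ be the centered Gaussian density with covariance $c_0t^{2H}\mathrm{Id}$. For a bounded measurable function $g$, set
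\[
\Theta_g(\tau)=\int_0^\tau\|g*p_t\|_\infty\,dt .
\]
Part (a) below is a variant of Khasminskii's lemma \cite{Kh}.

\begin{lemma}\label{khas}
\begin{itemize}
\item[(a)] If $\Theta_{|g|}(\tau)\le\frac12$, then $\log\mathcal Z_T(g)\le2\Theta_g(\tau)(1+T/\tau)$.
\item[(b)] If $h$ is measurable, $|h|\le\theta$, $\theta\ge1$ and $r\le1$, then $\log\mathcal Z_T(h-h*k_r)\le Cr\theta^{1+H}(T+1)$.
\item[(c)] If $Hd<1$, there is $\alpha\in(0,\frac12)$ such that, for all $r\le1$ and $x\in\R^d$,
\[
\log\mathcal Z_T\big(\pm r^{-2\alpha}(k_{r/2}-k_r)(\cdot-x)\big)\le C(T+1).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Pitt's bound, $|\E[g(B(t))|\cF_s]|\le\|g*p_{t-s}\|_\infty$. For $0\le v-u\le\tau$, write
\[
\E\Big[\exp\int_u^vg(B(s))\,ds\,\Big|\,\cF_u\Big]
=1+\sum_{n\ge1}\E\Big[\int_{u<s_1<\dots<s_n<v}\prod_{i=1}^ng(B(s_i))\,ds\,\Big|\,\cF_u\Big].
\]
Condition on $\cF_{s_{n-1}}$, where $s_0=u$, and integrate over $s_n$. This gives a factor of absolute value at most $\Theta_g(\tau)$. Each remaining variable then gives at most $\Theta_{|g|}(\tau)$. So the left side is at most $1+2\Theta_g(\tau)$, and we iterate over $\lceil T/\tau\rceil$ intervals.

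(b) Take $g=h-h*k_r$ and $\tau=1/(4\theta)$. Then $\Theta_{|g|}(\tau)\le\frac12$ and $\|g*p_t\|_\infty\le\theta\|p_t-p_t*k_r\|_1\le C\theta rt^{-H}$. Apply (a).

(c) Fix $\gamma\in(0,1]$ with $H(d+\gamma)<1$, and let $g=\pm\theta(k_{r/2}-k_r)(\cdot-x)$ with $\theta\ge1$. We have
\[
\||g|*p_t\|_\infty\le C\theta t^{-Hd},\qquad
\|g*p_t\|_\infty\le C\theta t^{-Hd}\min(1,rt^{-H})\le C\theta r^\gamma t^{-H(d+\gamma)} .
\]
Thus (a) applies with $\tau=c\theta^{-1/(1-Hd)}$, and gives the bound $Cr^\gamma\theta^{(1+H\gamma)/(1-Hd)}(T+1)$. Take $2\alpha=\gamma(1-Hd)/(1+H\gamma)$ and $\theta=r^{-2\alpha}$.
\end{proof}

The last lemma reduces nonlinear functionals to polynomially many linear ones.

\begin{lemma}\label{net}
Let $M\ge1$ and $\eta>0$. There is $C=C(M,\eta,d)$ with the following property. For each $T\ge1$ there is a family $\mathcal N_T$ of at most $CT^C$ nonnegative step functions, each supported on at most $C$ cubes of a fixed grid, such that every $M$-Lipschitz function $u\ge0$ with $\int u\le M$ and support in $D_{2T^2}$ satisfies $v\le u\le v+2\eta$ for some $v\in\mathcal N_T$.
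\end{lemma}

\begin{proof}
Use cubes $Q$ of diameter $\eta/M$, and let $v=\eta\lfloor\eta^{-1}\inf_Qu\rfloor$ on $Q$. Since $\int v\le M$, both the number of cubes on which $v>0$ and the values of $v/\eta$ are at most $M/(\eta\,\vol(Q))$. Each of these cubes has at most $CT^{2d}$ possible positions.
\end{proof}

\section{Proof of Theorem \ref{th1}}

The limit (\ref{Lambda}) exists by Proposition \ref{upper}. The function $I$ is a supremum of continuous affine functions, so it is convex and lower semicontinuous. Since $\Lambda\ge0=\Lambda(0)$, we have $I\ge0=I(0)$. Chebyshev's inequality and a finite covering give the upper bound for compact sets \cite[Theorem 4.5.3]{DZ}, hence for all closed subsets of $\cM$. We turn to the lower bound.

\begin{proposition}\label{lower}
Let $I(\mu)<\infty$, $F=(f_1,\dots,f_m)\in(\Lip)^m$ and $\eps>0$. Then
\[
\liminf_{T\to\infty}\frac1T\log P\big(|\mu_T(F)-\mu(F)|<3\eps\big)\ge-I(\mu).
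\]
\end{proposition}

\begin{proof}
\step1 Put $z=\mu(F)$. For $\theta\in\R^m$, let $g(\theta)=\Lambda(\theta\cdot F)$ and $g_n(\theta)=\Lambda_{n,n^2}(\theta\cdot F)$. The functions $g_n$ are smooth, convex and uniformly Lipschitz. By (\ref{window}) and Proposition \ref{limR}, they converge to $g$, hence locally uniformly. Also $\theta\cdot z-g(\theta)\le I(\mu)$.

The concave function $\theta\cdot z-g_n(\theta)-\eps|\theta|$ vanishes at the origin. For large $n$ it is negative on the sphere of radius $(I(\mu)+1)/\eps$. So it attains its maximum at a point $\theta_n$ inside this sphere. The first order condition says that $z_n=\nabla g_n(\theta_n)$ satisfies $|z-z_n|\le\eps$ and $\theta_n\cdot(z-z_n)=\eps|\theta_n|$. Therefore the Legendre transform of $g_n$ satisfies
\[
g_n^*(z_n)=\theta_n\cdot z_n-g_n(\theta_n)\le\theta_n\cdot z-g_n(\theta_n)\le I(\mu)+o(1)\qquad(n\to\infty).
\]

\step2 Fix $n$, and take $R=n$ and $\ell=n^2$. Let $\zeta_j$ be the average of $F(U_R(t))$ over the $j$th window of length $\ell$. These vectors are independent and identically distributed, with Cram\'er rate function $\ell g_n^*$. Let $\overline\zeta_T$ be their mean over the windows contained in $[0,T]$. Cram\'er's theorem gives
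\[
\liminf_{T\to\infty}\frac1T\log P(|\overline\zeta_T-z|<2\eps)\ge-g_n^*(z_n).
\]
The event $\{\sup_{t\le T}|Y_R(t)|\le\delta_R\}$ is independent of $\overline\zeta_T$. On this event, $|\mu_T(F)-\overline\zeta_T|\le C(\delta_R+n^{-1})$ for large $T$, where $C$ depends only on $F$. This is less than $\eps$ if $n$ is large. By Lemma \ref{dec}(c), the lower limit in the statement is then at least $-g_n^*(z_n)-C\delta_n$. Let $n\to\infty$.
\end{proof}

\begin{proposition}\label{props}
Properties (i) and (ii) of Theorem \ref{th1} hold. Moreover, if $I(\mu)<\infty$, $r\le1$ and $\theta\ge1$, then
\begin{equation}\label{tv}
\|\mu-\mu*k_r\|_{\mathrm{TV}}\le I(\mu)/\theta+Cr\theta^H .
\end{equation}
If in addition $Hd<1$, the density $\rho$ of $\mu$ satisfies
\begin{equation}\label{sup}
\|\rho-\mu*k_r\|_\infty\le C(1+I(\mu))\,r^{2\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
\step1 The functional $\Lambda$ is invariant under orthogonal maps, because the law of $B$ is. It is invariant under translations by Proposition \ref{limR}. Self-similarity gives $\Lambda(V(r\,\cdot))=r^{1/H}\Lambda(r^{-1/H}V)$. These facts give the behavior of $I$ under isometries and dilations.

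\step2 Let $\mu$ have mass $m>0$. We show that $I(\mu)=mI(\mu/m)$, which implies the last part of (i). Convexity gives $I(\mu)\le mI(\mu/m)$.

For the converse, fix $V\in\Lip$. Put $V_n=V-\Lambda(V)\chi_n$, where $\chi_n$ is $1$-Lipschitz and $\mathbf 1_{D_n}\le\chi_n\le\mathbf 1_{D_{n+1}}$. Since $\Lambda(V)\ge0$, all the $V_n$ belong to a single class $\cK_M$. If $x_n\to x$, then $V_n^{x_n}\to V^x-\Lambda(V)$ pointwise. If $|x_n|\to\infty$, then $V_n^{x_n}\le V^{x_n}\to0$. By dominated convergence,
\[
\limsup_{n\to\infty}\,\sup_x\Lambda_{R,\ell}(V_n^x)\le\Big(\sup_x\Lambda_{R,\ell}(V^x)-\Lambda(V)\Big)^+ .
\]
Let $\ell\to\infty$ and use (\ref{window}) and (\ref{compare}). We obtain $\limsup_n\overline\Lambda_R(V_n)\le C_M\delta_R$. The finite set $\cR$ in (\ref{up1}) does not depend on $n$, and $\eps$ and $R_0$ are arbitrary, so $\limsup_n\Lambda(V_n)\le0$. Thus
\[
I(\mu)\ge\liminf_{n\to\infty}\{\mu(V_n)-\Lambda(V_n)\}\ge\mu(V)-m\Lambda(V).
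\]
The supremum of the right side over $V$ is $mI(\mu/m)$.

\step3 If $\mu\ne0$, take $0\le V\in\Lip$ with $\mu(V)>0$. By Lemma \ref{khas}(a), $\Lambda(V/(2\Theta_V(\tau)))\le1/\tau$. Since $\Theta_V(\tau)=o(\tau)$ as $\tau\to\infty$, we get $I(\mu)\ge\mu(V)/(2\Theta_V(\tau))-1/\tau>0$ for large $\tau$.

The probability measures on $D_1$ form a compact subset of $\cM$. By Lemma \ref{small}, $\mu_T$ belongs to it with probability at least $e^{-C(1+T)}$. The upper bound shows that it contains some $\gamma$ with $I(\gamma)<\infty$. Let $\gamma_r$ be the dilation of $\gamma$ by $r$. For $\mu\in\cM$ and $V\in\Lip$,
\[
(\mu*\gamma_r)(V)-\Lambda(V)\le\int\big(\gamma_r(V^x)-\Lambda(V^x)\big)\mu(dx)\le I(\gamma_r).
\]
Since $\mu*\gamma_r\to\mu$ as $r\to0$, the function $I$ is finite on a dense set.

\step4 If $h\in\Lip$ and $|h|\le1$, Lemma \ref{khas}(b) gives $\theta\mu(h-h*k_r)\le I(\mu)+Cr\theta^{1+H}$. This is (\ref{tv}). So $\mu*k_r\to\mu$ in total variation, and $\mu$ has a density. If $Hd<1$, Lemma \ref{khas}(c) gives in the same way $\|\mu*k_{r/2}-\mu*k_r\|_\infty\le(I(\mu)+C)r^{2\alpha}$. Summing over the scales $2^{-j}r$ shows that the density is bounded and continuous, and proves (\ref{sup}).
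\end{proof}

\noindent\textbf{Proof of Theorem \ref{th1}.} The sets which appear in Proposition \ref{lower} form a neighborhood base at $\mu$, so the lower bound holds for every open set. The upper bound was obtained above, and Proposition \ref{props} gives the remaining assertions. \hfill\rule{0.5em}{0.5em}

\medskip
Varadhan's lemma now yields the dual formula
\begin{equation}\label{dual}
\Lambda(V)=\max_{\mu\in\cM}\{\mu(V)-I(\mu)\},\qquad V\in\Lip .
\end{equation}

\section{Proof of Theorems \ref{th2} and \ref{th3}}

When $Hd<1$ we write $\rho_T=L_T/T$ for the density of $\mu_T$.

\begin{proposition}\label{superexp}
If $Hd<1$, there is $C=C(H,d)$ such that, for all $r\le1$,
\[
\limsup_{T\to\infty}\frac1T\log P\big(\|\rho_T-\mu_T*k_r\|_\infty>Cr^\alpha\big)\le C-r^{-\alpha}.
\]
\end{proposition}

\begin{proof}
Let $r_j=2^{-j}r$ and $\Delta_j=\mu_T*(k_{r_{j+1}}-k_{r_j})$, so that $\rho_T-\mu_T*k_r=\sum_{j\ge0}\Delta_j$. By Lemma \ref{khas}(c), for every $x$,
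\[
P(|\Delta_j(x)|>r_j^\alpha)\le2\exp\big(C(T+1)-Tr_j^{-\alpha}\big).
\]
The function $\Delta_j$ has Lipschitz constant at most $Cr_j^{-d-1}$. On $\Omega_T$ it is supported in $D_{T^2+1}$. A union bound over a grid of mesh $r_j^{d+2}$ gives, for $T\ge1$,
\[
P\big(\Omega_T\cap\{\|\Delta_j\|_\infty>Cr_j^\alpha\}\big)\le C\,(T^2r_j^{-d-2})^d\exp\big(C(T+1)-Tr_j^{-\alpha}\big).
\]
Sum over $j$ and use (\ref{Omega}).
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th2}.} Let $X_T$ be the functional in question. By the extended contraction principle \cite[Theorem 4.2.23]{DZ}, it suffices to find $V_j\in\Lip$ such that $\mu(V_j)\to\mu(f)$ uniformly on each level set of $I$, and
\[
\lim_{j\to\infty}\limsup_{T\to\infty}\frac1T\log P(|X_T-\mu_T(V_j)|>\delta)=-\infty\qquad\text{for all }\delta>0 .
\]
Take $V_j=(f\mathbf 1_{D_{n_j}})*k_{1/j}$, with $n_j$ so large that $\|V_j-f*k_{1/j}\|_\infty\le1/j$. It remains to compare $f$ with $f*k_{1/j}$. If $f$ is bounded, the first requirement follows from (\ref{tv}). The second follows from Chebyshev's inequality and Lemma \ref{khas}(b), applied to arbitrarily large multiples of $\pm f$. If $Hd<1$ and $f$ is a finite signed measure, we use
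\[
\Big|\int\rho\,df-\int(f*k_r)\,\rho\,dx\Big|\le|f|(\R^d)\,\|\rho-\rho*k_r\|_\infty,
\]
together with (\ref{sup}) and Proposition \ref{superexp}. \hfill\rule{0.5em}{0.5em}

\bigskip
\noindent\textbf{Proof of Theorem \ref{th3}.} Let $q$ be the exponent conjugate to $p$, so that $\beta=Hd/q<1$. By scaling, $\|\rho_T\|_p$ has the law of $T^{-\beta}\|L_1\|_p$. We must therefore show that $\frac1T\log P(\|\rho_T\|_p\ge1)\to-\kappa_p$.

\step1 The ratio $I(\rho)/\|\rho\|_p^{1/\beta}$ is invariant under dilations. By Theorem \ref{th1}(i), it does not decrease when $\rho$ is multiplied by $m\le1$. Hence
\begin{equation}\label{GN}
I(\rho)\ge\kappa_p\|\rho\|_p^{1/\beta}\quad\text{whenever }I(\rho)<\infty,
\qquad\sup_{I(\rho)\le1}\|\rho\|_p=\kappa_p^{-\beta}.
\end{equation}
By (\ref{sup}) with $r=1$, the supremum is finite, so $\kappa_p>0$. Since $I$ is finite at some probability density, $\kappa_p<\infty$.

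\step2 The norm $\|\mu\|_p=\sup\{\mu(g):g\in\Lip,\ \|g\|_q\le1\}$ is lower semicontinuous on $\cM$. So $\{\|\mu\|_p>1\}$ is open. By dilation, the infimum of $I$ on this set is $\kappa_p$. Theorem \ref{th1} gives the lower bound.

\step3 Fix $\eps\in(0,\frac12)$. We have $\|\rho_T-\mu_T*k_r\|_p\le2\|\rho_T-\mu_T*k_r\|_\infty^{1/q}$. By Proposition \ref{superexp} we can fix $r$ such that, for large $T$, this is at most $\eps$ outside an event of probability $e^{-\kappa_pT}$.

On $\Omega_T$, Lemma \ref{net} applies to $u=\mu_T*k_r$, with $(2\eta)^{1/q}=\eps$. It provides $v\in\mathcal N_T$ with $v\le u$ and $\|u-v\|_p\le\eps$. For each nonzero $v\in\mathcal N_T$, choose $g_v\ge0$ supported in the support of $v$, with $\|g_v\|_q=1$ and $\int g_vv=\|v\|_p$. Then $\mu_T(g_v*k_r)=\int g_vu\ge\|v\|_p$. Consequently,
\[
P(\|\rho_T\|_p\ge1)\le e^{-\kappa_pT}+P(\Omega_T^c)+\sum_{0\ne v\in\mathcal N_T}P\big(\mu_T(g_v*k_r)\ge1-2\eps\big).
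\]
Let $\theta=\kappa_p/\beta$. The functions $\theta g_v*k_r$ belong to $\cK_M\cap\Lip$ for some $M$ independent of $v$ and $T$. By (\ref{dual}), H\"older's inequality and (\ref{GN}),
\[
\Lambda(\theta g_v*k_r)\le\sup_{s\ge0}\{\theta s-\kappa_ps^{1/\beta}\}=\theta-\kappa_p .
\]
By Chebyshev's inequality and the uniform bound (\ref{up2}), each term of the sum is at most $\exp(-T(\kappa_p-2\eps\theta-o(1)))$, uniformly in $v$. There are at most $CT^C$ terms, and $\eps$ is arbitrary. \hfill\rule{0.5em}{0.5em}

\medskip
Since $I$ is translation invariant, Theorem \ref{th2} with $f=\delta_0$ gives $\log P(L_1(0)\ge a)\sim-\kappa_\infty a^{1/(Hd)}$. This identifies $\kappa_\infty$ with the constant of \cite{CLRS}.

\section{Proof of Theorem \ref{th4}}

The minimum defining $\lambda$ is taken over a compact set. By Step 3 of the proof of Proposition \ref{props}, $0<\lambda<\infty$. By dilation, the minimum of $I$ over the probability measures on $D_b$ is $\lambda b^{-1/H}$.

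\begin{proposition}\label{hard}
The limit (\ref{ball}) holds.
\end{proposition}

\begin{proof}
The upper bound follows from Theorem \ref{th1}. For $\delta\in(0,\frac14)$, let $E=\{\mu_T(D_b)\ge1-\delta\}$. The set of measures which give mass more than $1-\delta$ to the interior of $D_b$ is open, so
\[
\liminf_{T\to\infty}\frac1T\log P(E)\ge-\lambda b^{-1/H}.
\]
We have to remove the excursions outside the ball.

Fix $\eps,h>0$ and let $T=nh$. On $E$, for at least half of the values $u\in[0,h)$, at most $2\delta n$ of the points $B(u+jh)$, $0\le j<n$, lie outside $D_b$. By Fubini's theorem and a union bound, there are a deterministic $u$ and a deterministic set $\mathcal J$ of at most $2\delta n$ indices such that
\[
P\big(|B(u+jh)|\le b\text{ for all }j\notin\mathcal J\big)\ge\tfrac12\,e^{-n\chi(\delta)}P(E).
\]
Here $e^{n\chi(\delta)}$ bounds the number of possible sets $\mathcal J$, and $\chi(\delta)\to0$ as $\delta\to0$.

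The times $u+jh$, $j\notin\mathcal J$, divide $[0,T]$ into intervals. At most $n+1$ of them have length at most $h$, and the others have total length at most $4\delta T$. On each interval we require that $B$ stay within $\eps$ of its value at the left endpoint. For an interval of length $t$, this has probability $\pi(t)=P(\sup_{s\le t}|B(s)|\le\eps)$. By Lemma \ref{small}, $\pi(t)\ge e^{-C_{h,\eps}t}$ for $t\ge h$. All these events are symmetric and convex, so the correlation inequality gives
\[
P\Big(\sup_{t\le T}|B(t)|\le b+\eps\Big)\ge\tfrac12\,e^{-n\chi(\delta)}P(E)\,\pi(h)^{n+1}e^{-4C_{h,\eps}\delta T}.
\]
Let $T\to\infty$, then $\delta\to0$, and then $h\to0$. By Fernique's theorem, $h^{-1}\log\pi(h)\to0$. Using monotonicity in $T$, we find that the lower limit in (\ref{ball}) for the radius $b+\eps$ is at least $-\lambda b^{-1/H}$. Since $b$ and $\eps$ are arbitrary, the proof is complete.
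\end{proof}

We recall the rearrangement inequality of Brascamp, Lieb and Luttinger \cite{BLL}. An integral $\int_{\R^{nd}}\prod_if_i(\sum_ja_{ij}x_j)\,dx$, with real $a_{ij}$ and nonnegative $f_i$ vanishing at infinity, does not decrease when each $f_i$ is replaced by its symmetric decreasing rearrangement. For distinct positive times, the density of $(B(t_1),\dots,B(t_n))$ has the form $c\prod_i\exp(-|\sum_ja_{ij}x_j|^2)$. Hence, if $\vol(G)\le\vol(D_b)$, every moment of $\mu_T(G)$ is at most the corresponding moment of $\mu_T(D_b)$, and
\begin{equation}\label{bll}
\E e^{\theta T\mu_T(G)}\le\E e^{\theta T\mu_T(D_b)}\qquad(\theta\ge0).
\end{equation}

\medskip
\noindent\textbf{Proof of Theorem \ref{th4}.} Put $\tau=T^{Hd/(1+Hd)}$. By scaling, $\vol(S_T)$ has the law of $\tau\,\vol(S')$, where $S'$ is the sausage of radius $a\tau^{-1/d}$ around $B([0,\tau])$. The limit stated in the theorem is $-m$, where
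\[
m=\min_{b>0}\{\nu\omega_db^d+\lambda b^{-1/H}\}.
\]
The lower bound follows from Proposition \ref{hard}, by confining $B$ to the optimal ball. For the upper bound we follow the idea of \cite{DV2} of a union bound over exponentially many test functions.

\step1 Fix $\eps\in(0,\frac16)$. For $1\le j\le1+2m/(\nu\eps)$, let $b_j$ be the radius of the ball of volume $j\eps$. The map $\mu\mapsto\mu(D_b)$ is upper semicontinuous. So the upper half of Varadhan's lemma \cite[Lemma 4.3.6]{DZ} gives
\[
\limsup_{\tau\to\infty}\frac1\tau\log\E e^{-\theta\tau(1-\mu_\tau(D_b))}\le-\min_{\mu\in\cM}\{\theta(1-\mu(D_b))+I(\mu)\}.
\]
By compactness, the minimum increases to $\lambda b^{-1/H}$ as $\theta\to\infty$. Fix $\theta\ge1$ such that it is at least $\lambda b_j^{-1/H}-\eps$ for every $b=b_j$. By Chebyshev's inequality and (\ref{bll}), uniformly over Borel sets $G$ with $\vol(G)\le j\eps$,
\begin{equation}\label{G}
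P\big(\mu_\tau(G)\ge1-\eps/\theta\big)\le\exp\big(-\tau(\lambda b_j^{-1/H}-2\eps-o(1))\big).
\end{equation}

\step2 Divide $\R^d$ into congruent cubes of diameter $a\tau^{-1/d}$. Let $\Gamma$ be the union of the cubes visited by $B$ up to time $\tau$. Then $\Gamma\subset S'$ and $\mu_\tau(\Gamma)=1$. The event $\{\vol(\Gamma)>m/\nu\}$ contributes at most $e^{-m\tau}$ to $\E e^{-\nu\tau\vol(S')}$.

Otherwise $\Gamma$ consists of at most $C\tau$ cubes and contains the origin. It is connected, two cubes being adjacent when their closures meet. There are at most $e^{C_1\tau}$ such sets. Put $\delta=\eps^2/\theta$ and $\theta'=(C_1+m+1)/\delta$. For each deterministic set $\Gamma_0$, Lemma \ref{khas}(b) gives
\[
P\big(\mu_\tau(\mathbf 1_{\Gamma_0}-\mathbf 1_{\Gamma_0}*k_r)>\delta\big)\le\exp\big(-\theta'\delta\tau+Cr(\theta')^{1+H}(\tau+1)\big).
\]
Fix $r\le1$ with $Cr(\theta')^{1+H}\le1$, and take the union bound. Outside an event of probability $e^{1-m\tau}$, if $\vol(\Gamma)\le m/\nu$, the function $u=\mathbf 1_\Gamma*k_r$ satisfies $\mu_\tau(u)\ge1-\delta$. Since $0\le u\le1$, this implies $\mu_\tau(\{u\ge1-\eps\})\ge1-\eps/\theta$.

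\step3 The function $u$ has Lipschitz constant at most $C/r$, integral $\vol(\Gamma)\le m/\nu$, and support in $D_{C\tau}$. For large $\tau$, Lemma \ref{net} with $\eta=\eps$ gives $v\in\mathcal N_\tau$ with $v\le u\le v+2\eps$. The set $G=\{v\ge1-3\eps\}$ satisfies
\[
\mu_\tau(G)\ge1-\eps/\theta,\qquad(1-3\eps)\vol(G)\le\vol(\Gamma)\le\vol(S').
\]
In particular $\vol(G)\le2m/\nu$. Summing over the at most $C\tau^C$ possible sets $G$, we get
\[
\E e^{-\nu\tau\vol(S')}\le Ce^{-m\tau}+\sum_Ge^{-\nu\tau(1-3\eps)\vol(G)}P\big(\mu_\tau(G)\ge1-\eps/\theta\big).
\]
For each $G$, choose $j$ with $(j-1)\eps\le\vol(G)<j\eps$ and apply (\ref{G}). Since $\nu j\eps+\lambda b_j^{-1/H}\ge m$, each term is at most $\exp(-\tau(m-C\eps-o(1)))$, where this $C$ depends only on $m$ and $\nu$. Let $\eps\to0$. \hfill\rule{0.5em}{0.5em}

\section{Proof of Theorem \ref{th5}}

By scaling, $\widehat\mu_t$ has the law of $\mu_{\log\log t}$. We metrize $\cM$ by
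\[
\mathrm{dist}(\mu,\mu')=\sum_i2^{-i}\min(1,|\mu(V_i)-\mu'(V_i)|)
\]
for a suitable sequence $V_i\in\Lip$, and we put $K=\{I\le1\}$.

\step1 For $\eps>0$, the minimum of $I$ on the compact set $\{\mathrm{dist}(\cdot,K)\ge\eps\}$ exceeds one. By Theorem \ref{th1} and the Borel--Cantelli lemma, $\mathrm{dist}(\widehat\mu_{w^n},K)\to0$ almost surely for each $w>1$. If $w^n\le t\le w^{n+1}$, $n$ is large and $V\in\Lip$, then
\[
|\widehat\mu_t(V)-\widehat\mu_{w^n}(V)|\le2(w-1)\|V\|_\infty+\sup_{1/w\le s\le1}\|V(s\,\cdot)-V\|_\infty .
\]
The right side tends to zero as $w\downarrow1$. So all the limit points of $\widehat\mu_t$ belong to $K$.

\step2 Let $I(\mu)<1$ and $\eps>0$. Choose $\gamma>1$ with $\gamma I(\mu)<1$, and put $t_n=\exp(n^\gamma)$. By Theorem \ref{th1},
\[
\sum_nP(\mathrm{dist}(\widehat\mu_{t_n},\mu)<\eps)=\infty .
\]
Let $r_n=\sqrt{t_{n-1}t_n}$, and let $B_n$ be the part of the integral (\ref{rep}) with $r_n<r\le r_{n+1}$. These processes are independent. By (\ref{var}), the increment of $B-B_n$ over a time $st_n$, $s\le1$, has second moment at most
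\[
C\min(st_n,r_n)^{2H}+Cr_{n+1}^{2H-2}(st_n)^2\le Ct_n^{2H}s^H\exp(-cn^{\gamma-1}).
\]
Dudley's entropy bound gives $\E\sup_{t\le t_n}|B(t)-B_n(t)|\le Ct_n^H\exp(-cn^{\gamma-1})$.

Let $\mu_n'$ be defined as $\widehat\mu_{t_n}$, with $B_n$ in place of $B$. By Markov's inequality, $\sum_nP(\mathrm{dist}(\mu_n',\widehat\mu_{t_n})>\eps)<\infty$. Hence the independent events $\{\mathrm{dist}(\mu_n',\mu)<2\eps\}$ have probabilities with infinite sum. The two Borel--Cantelli lemmas show that $\mathrm{dist}(\widehat\mu_{t_n},\mu)<3\eps$ infinitely often. By Theorem \ref{th1}(i), $\{I<1\}$ is dense in $K$. Taking a countable dense subset proves the first assertion.

\step3 If $Hd<1$, then $\|\widehat\mu_t\|_p=t^{\beta-1}(\log\log t)^{-\beta}\|L_t\|_p$. By the first assertion, lower semicontinuity of the norm and (\ref{GN}), the upper limit of this quantity is at least $\kappa_p^{-\beta}$. For $u>\kappa_p^{-\beta}$, Theorem \ref{th3} gives
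\[
P(\|\widehat\mu_t\|_p\ge u)=(\log t)^{-\kappa_pu^{1/\beta}+o(1)},
\]
which is summable along $t=w^n$. Since $\|L_t\|_p$ is nondecreasing in $t$, letting $w\downarrow1$ gives the reverse inequality. \hfill\rule{0.5em}{0.5em}

\end{document}
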